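\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\E{\mathbb E}\def\R{\mathbb R}\def\eps{\varepsilon}\def\de{{\rm d}}
\def\<{\langle}\def\>{\rangle}
\def\ALG{{\sf ALG}}\def\VAL{{\sf VAL}}\def\Par{{\sf P}}\def\normal{{\sf N}}
\def\cuL{\mathscr L}\def\cuB{\mathscr B}\def\cuE{\mathscr E}
\def\cF{\mathcal F}\def\cT{\mathcal T}\def\cR{\mathcal R}\def\cN{\mathcal N}
\def\bs{\boldsymbol\sigma}\def\bx{\boldsymbol x}\def\by{\boldsymbol y}
\def\bg{\boldsymbol g}\def\be{\boldsymbol e}\def\bze{\boldsymbol\zeta}
\def\bM{\boldsymbol M}\def\bD{\boldsymbol D}\def\bF{\boldsymbol F}
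\def\bG{\boldsymbol G}\def\bZ{\boldsymbol Z}\def\bX{\boldsymbol X}

\title{The Gradient Complexity of Optimizing Ising Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
El Alaoui, Montanari and Sellke showed that message passing brings the energy of an Ising mixed $p$-spin model within $\eps$ of a value $\ALG$, defined by an extended Parisi formula, provided that this formula has a minimizer. Their algorithm evaluates the gradient an unspecified number $C(\eps)$ of times. We determine the best possible $C(\eps)$. For every mixture $\xi$, and with no assumption on the minimizer,
\[
\frac{1+o(1)}{2\eps}\Big(\int_0^1\sqrt{\xi''(t)\gamma_*(t)}\,\de t\Big)^2
\]
gradient evaluations are both necessary and sufficient. Here $\gamma_*$ is the order parameter of the extended formula, and the constant is always positive and finite. The lower bound allows unlimited computation and batches of parallel queries. The result holds in dimension $N$ whenever $(\log N/N)^{1/3}\ll\eps\ll1$. We also find the optimal limiting energy for each fixed number of evaluations, and give an algorithm whose expected total energy is at least $N\cdot\ALG-O(\sqrt N)$.
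\end{abstract}

\section{Introduction}

Let $\bG^{(p)}\in(\R^N)^{\otimes p}$, $p\ge2$, be independent tensors with i.i.d.\ standard normal entries. We study the maximization over $\Sigma_N=\{-1,+1\}^N$ of the Hamiltonian
\[
H_N(\bx)=\sum_{p\ge2}\frac{c_p}{N^{(p-1)/2}}\<\bG^{(p)},\bx^{\otimes p}\>.
\]
Its covariance is $\E H_N(\bx)H_N(\by)=N\xi(\<\bx,\by\>/N)$, where $\xi(t)=\sum_pc_p^2t^p$. Our only assumptions on the mixture $\xi$ are that it is not identically zero and that it is finite at some $t>1$.

Let $\cuL$ be the set of functions $\gamma:[0,1)\to\R_{\ge0}$ such that $\xi''\gamma$ is integrable and has bounded variation on $[0,t]$ for each $t<1$. For $\gamma\in\cuL$, let $\Phi_\gamma$ solve
\[
\partial_t\Phi_\gamma+\tfrac12\xi''(t)\big(\partial_x^2\Phi_\gamma+\gamma(t)(\partial_x\Phi_\gamma)^2\big)=0,\qquad\Phi_\gamma(1,x)=|x|,
\]
and set
\begin{equation}\label{eq:ALG}
\Par(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\xi''(t)\gamma(t)\,\de t,\qquad\ALG=\inf_{\gamma\in\cuL}\Par(\gamma).
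\end{equation}
Restricting the infimum to non-decreasing $\gamma$ gives the limit of $\max_{\Sigma_N}H_N/N$ \cite{AC17}. The unrestricted infimum has an algorithmic meaning.

\begin{theorem}[{\cite[Theorem 3]{AMS21}}]\label{thm:AMS}
Suppose that the infimum in \eqref{eq:ALG} is attained. For each $\eps>0$, a message passing algorithm that evaluates $\nabla H_N$ at $C(\eps)$ points, followed by a rounding step, finds $\bs\in\Sigma_N$ with $H_N(\bs)/N\ge\ALG-\eps$ with probability tending to one.
\end{theorem}

Each gradient evaluation reads the whole input, so $C(\eps)$ governs the running time. We ask how small it can be made, by any method. We prove three results.
\begin{enumerate}
\item The best limiting energy reachable with $k$ gradient evaluations is a number $\ALG_k$, given by a finite-dimensional formula of Parisi type. Making $o(N)$ parallel evaluations in each of $k$ rounds does not increase it.
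\item For every mixture, $\ALG-\ALG_k\sim\kappa/k$ with an explicit $\kappa\in(0,\infty)$. Thus Theorem \ref{thm:AMS} holds without its hypothesis, and the optimal $C(\eps)$ is $(\kappa+o(1))/\eps$.
\item The order $1/k$ is achieved, for all $k\le\sqrt N$, by an algorithm whose update rules are computed by a linear program of size polynomial in $k$.
\end{enumerate}

\subsection{Further background}

Optimization by orthogonal increments was introduced by Subag \cite{Sub21} on the sphere and by Montanari \cite{Mon19} for the Sherrington--Kirkpatrick (SK) model $\xi(t)=t^2/2$. Sellke \cite{Sel21} treated external fields. For even mixtures, Huang and Sellke \cite{HS21} proved that Lipschitz algorithms cannot exceed $\ALG$. That result does not say how fast $\ALG$ can be approached. Theorem 2 of \cite{AMS21} uses $C/\eps^2$ iterations for fixed regular update rules, but the rules needed in Theorem \ref{thm:AMS} change with $\eps$.

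The closest quantitative result is due to Herman, Chakrabarti, Kim and Ozgul \cite{HCKO26}. For the SK model they reach accuracy $\eps$ with $O(1/\eps)$ matrix--vector products when $N\gtrsim\eps^{-2}\log^2(1/\eps)$. They assume that the Parisi measure has full support and that the Parisi solution is available through an oracle, and they leave optimality open. The support property is the subject of the preprint \cite{Che26}, which builds on \cite{Lop26}. We obtain the matching lower bound and the sharp constant, and we do so for all mixtures.

Our iteration shares three ideas with \cite{HCKO26}. Orthogonalized queries are completed with independent noise to give exactly Gaussian answers, a construction due to Reeves \cite{Ree25}. One query serves a whole time interval of the limiting diffusion. The martingale property controls the projection errors. We also use Gaussian conditioning in the manner of \cite{Bol14,BM11}, the control representation of the Parisi PDE \cite{AC15,JT16}, and its dual form in terms of martingales \cite{AMS21,Mou23}. Exact optimality results for a fixed number of first-order steps are known in statistical estimation \cite{CMW20}.

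\subsection{Notations}

For $\bx,\by\in\R^N$ we write $\<\bx,\by\>_N=\<\bx,\by\>/N$ and $\|\bx\|_N^2=\<\bx,\bx\>_N$. The unit ball and orthonormality in $\R^N$ refer to this scalar product. The Euclidean norm in other spaces is $|\cdot|$. Constants $C,c>0$ depend only on $\xi$, unless stated otherwise. We set
\[
T=\xi'(1),\qquad r=(\xi')^{-1}:[0,T]\to[0,1].
\]
The function $r$ is concave and smooth on $(0,T]$, with $r'\ge1/\xi''(1)$. Results of \cite{AMS21} are numbered as in its arXiv version.

\section{Achievability and optimality}

\subsection{Value achieved with $k$ gradient evaluations}

\begin{definition}
A \emph{$(k,d)$-algorithm} works in $k$ rounds. In each round it chooses at most $d$ points of the unit ball and receives $H_N$ and $\nabla H_N$ at these points. It then outputs $\bs\in[-1,1]^N$. All choices are measurable functions of the earlier answers and of an independent random seed.
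\end{definition}

Let $\cT_k$ be the set of vectors $t$ with $0\le t_1\le\dots\le t_k\le1$. Put $t_0=0$ and
\[
b_j(t)=\sqrt{\xi'(t_j)-\xi'(t_{j-1})}.
\]
For $t\in\cT_k$ and $a\in\R_{\ge0}^k$, define $1$-Lipschitz functions by $\Phi_{k+1}(x)=|x|$ and
\begin{equation}\label{eq:rec}
\Phi_j(x)=\max_{m\in\R}\Big\{\E\,\Phi_{j+1}\big(x+a_jm+b_j(t)g\big)-\tfrac12a_jm^2\Big\},\qquad g\sim\normal(0,1).
\end{equation}
Finally let
\[
\Par_k(t,a)=\Phi_1(0)-\frac12\sum_{j=1}^ka_jt_j,\qquad\ALG_k=\sup_{t\in\cT_k}\ \inf_{a\in\R^k_{\ge0}}\Par_k(t,a).
\]

\begin{theorem}\label{thm:exact}
Let $k,d\ge1$ and $kd\le N$.
\begin{itemize}
\item[$(a)$] There is a $(k,1)$-algorithm with output $\bs\in\Sigma_N$ such that
\[
\E\Big|\frac{H_N(\bs)}N-\ALG_k\Big|\le C\sqrt{\frac kN}.
\]
\item[$(b)$] The output of every $(k,d)$-algorithm satisfies
\[
\E\Big(\frac{H_N(\bs)}N-\ALG_k\Big)_+\le C\sqrt{\frac{kd}N\log\frac{eN}{kd}}.
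\]
\end{itemize}
\end{theorem}

The proof is in Section \ref{sec:exact}.

\subsection{The optimal number of evaluations}

The order parameter can be defined whether or not the infimum in \eqref{eq:ALG} is attained.

\begin{proposition}\label{prop:gamma}
If $\gamma_n\in\cuL$ and $\Par(\gamma_n)\to\ALG$, then the measures $\gamma_n(t)\de t$ converge vaguely on $(0,1)$ to a limit that does not depend on the sequence. The density $\gamma_*$ of its absolutely continuous part is positive almost everywhere.
\end{proposition}

Under the hypothesis of Theorem \ref{thm:AMS}, $\gamma_*$ is simply the minimizer. Our main result is the following.

\begin{theorem}\label{thm:rate}
For every mixture and every $k\ge1$, we have $0\le\ALG-\ALG_k\le\sqrt{\xi''(1)}/(k+1)$. Moreover
\[
\lim_{k\to\infty}k\,(\ALG-\ALG_k)=\kappa,\qquad\kappa:=\frac12\Big(\int_0^1\sqrt{\xi''(t)\gamma_*(t)}\,\de t\Big)^2\in(0,\infty).
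\]
\end{theorem}

Proposition \ref{prop:gamma} is proved in Section \ref{sec:var}. Theorem \ref{thm:rate} and the next corollary are proved in Section \ref{sec:rate}.

\begin{corollary}\label{cor}
Fix $\eta\in(0,1)$. Let $\eps=\eps_N\to0$ and $d=d_N\ge1$ satisfy $d\log N=o(\eps^3N)$.
\begin{itemize}
\item[$(a)$] With $\lceil(1+\eta)\kappa/\eps\rceil$ gradient evaluations, one can find $\bs\in\Sigma_N$ such that $H_N(\bs)/N\ge\ALG-\eps$ with probability tending to one.
\item[$(b)$] If $k\le(1-\eta)\kappa/\eps$, every $(k,d)$-algorithm reaches this energy with probability tending to zero.
\end{itemize}
\end{corollary}

\begin{remark}
Under the no-overlap gap assumption, $\ALG$ is the limiting ground state energy and $\gamma_*$ is the Parisi minimizer \cite[Section 6.3]{AMS21}. According to \cite[Theorem 1.3]{Che26}, which our proofs do not use, this covers the SK model. There the corollary counts the matrix--vector products needed to approximate the ground state. On the sphere the same Hamiltonian is optimized by the Lanczos method in about $\eps^{-1/2}$ products. The positivity of $\kappa$ rules out such an acceleration on the hypercube.
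\end{remark}

The last result accounts for all the computation. We charge unit cost for real arithmetic, for uniform and Gaussian samples, and for evaluating square roots, $\xi'$ and the normal distribution function.

\begin{theorem}\label{thm:eff}
For $1\le k\le N$ there is an algorithm that uses $k$ gradient evaluations and $O(k^2N)+k^{O(1)}$ further operations, and outputs $\bs\in\Sigma_N$ with
\[
\E\Big(\ALG-\frac Ck-\frac{H_N(\bs)}N\Big)_+\le C\sqrt{\frac kN},\qquad\frac{\E H_N(\bs)}N\ge\ALG-\frac Ck-\frac{Ck}N.
\]
In particular, $k=\lceil\sqrt N\rceil$ gives $\E H_N(\bs)\ge N\cdot\ALG-C\sqrt N$.
\end{theorem}

\begin{remark}
The lower bounds count queries. They say nothing about algorithms that access the coefficients of $H_N$ in other ways. We also do not determine the sharp constant when $\eps\lesssim(\log N/N)^{1/3}$.
\end{remark}

\section{Message passing algorithms}

\subsection{Schemes and duality}

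An algorithm will be specified by the law of a single coordinate.

\begin{definition}
A \emph{$k$-step scheme} consists of a filtration $\cF_1\subseteq\dots\subseteq\cF_{k+1}$, an $\cF_{k+1}$-measurable sign $\sigma\in\{\pm1\}$, and standard normal variables $g_1,\dots,g_k$, with $g_j$ measurable for $\cF_{j+1}$ and independent of $\cF_j$. We write
\[
M_j=\E[\sigma|\cF_j],\qquad q_j=\E M_j^2,\qquad\rho_j=\E[\sigma g_j],\qquad\cuE(t)=\sum_{j=1}^kb_j(t)\rho_j.
\]
The \emph{value} of the scheme is $\cuE(q)$, where $q=(q_1,\dots,q_k)\in\cT_k$. The supremum of all values is $\VAL_k$.
\end{definition}

By Bessel's inequality, $|\rho|\le1$. In continuous time, an \emph{admissible martingale} is a right-continuous martingale $(M(s))_{s\in[0,T]}$ with values in $[-1,1]$, together with a standard Brownian motion $B$ of the same filtration. The initial value $M(0)$ is arbitrary. We write $q(s)=\E M(s)^2$.

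\begin{lemma}\label{lem:embed}
Fix a scheme and $t\in\cT_k$ with $t_j\le q_j$ for all $j$. Put $t_{k+1}=1$ and $s_j=\xi'(t_j)$. There is an admissible martingale such that
\[
\E[M(T)B_T]=\cuE(t),\qquad q(s)\ge t_j\quad\text{for }s\ge s_{j-1},\ 1\le j\le k+1.
\]
Moreover $\cuE(t)\le\VAL_k$.
\end{lemma}

\begin{proof}
Construct $B$ with $B_{s_j}-B_{s_{j-1}}=b_j(t)g_j$ for $j\le k$, using independent Brownian bridges and an independent continuation after $s_k$. Let $\cF(s)$ be generated by $B$ up to time $s$ and by all $\cF_j$ with $s_{j-1}\le s$, with the usual augmentation. Then $B$ is a Brownian motion of this filtration, and $M(s)=\E[\sigma|\cF(s)]$ has the stated properties.

Now set $s'_0=0$ and $s'_j=\xi'(q(s'_{j-1}))$. This sequence is non-decreasing, and $s'_j\ge s_j$ by induction. Form a new scheme from $\sigma$, the $\sigma$-algebras $\cF(s'_{j-1})$, and the normalized increments of $B$ on $[s'_{j-1},s'_j]$. If an interval has length zero, use an independent normal variable instead. The value of this scheme is $\E[\sigma B_{s'_k}]=\E[\sigma B_{s_k}]=\cuE(t)$.
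\end{proof}

\begin{proposition}\label{prop:dual}
We have $\VAL_k=\ALG_k$. For each $t\in\cT_k$ and $\Lambda>0$ there is $a\in\R^k_{\ge0}$ with
\[
\sum_ja_j\le\Lambda,\qquad\Par_k(t,a)\le\ALG_k+\frac{\xi''(1)}{2\Lambda}.
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:lagr}
\Par_k(t,a)=\sup_{\text{schemes}}\Big\{\cuE(t)+\frac12\sum_ja_j(q_j-t_j)\Big\}.
\end{equation}
For bounded $\cF_j$-measurable $m_j$, put $X=\sum_j(a_jm_j+b_j(t)g_j)$. Then
\[
\E\Big[\sigma X-\frac12\sum_ja_jm_j^2\Big]=\cuE(t)+\frac12\sum_ja_j\big(q_j-\E(m_j-M_j)^2\big).
\]
By \eqref{eq:rec}, the left side is at most $\Phi_1(0)$. Taking $m_j=M_j$ gives one inequality in \eqref{eq:lagr}. The left side equals $\Phi_1(0)$ when the $m_j$ are the maximizers in \eqref{eq:rec}, which can be taken in $[-1,1]$, and $\sigma$ is the sign of $X$. This gives the other inequality. Choosing $t=q$ in \eqref{eq:lagr} shows that $\ALG_k\ge\VAL_k$.

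The set of attainable pairs $(\rho,q)$ is convex, because two schemes can be mixed by a coin placed in $\cF_1$. The minimax theorem therefore gives
\[
\min_{a\ge0,\ \sum a_j\le\Lambda}\Par_k(t,a)=\sup_{\text{schemes}}\Big\{\cuE(t)-\frac{\Lambda\eta}2\Big\},\qquad\eta=\max_j(t_j-q_j)_+.
\]
Let $t'_j=(t_j-\eta)_+\le q_j$. Since $\xi''$ is non-decreasing, $b_j(t')\le b_j(t)$. Hence
\[
|b(t)-b(t')|^2\le|b(t)|^2-|b(t')|^2\le\xi''(1)\eta.
\]
By Lemma \ref{lem:embed}, $\cuE(t)\le\VAL_k+\sqrt{\xi''(1)\eta}$. Maximizing over $\eta$ bounds the minimum above by $\VAL_k+\xi''(1)/(2\Lambda)$. Letting $\Lambda\to\infty$ gives $\ALG_k\le\VAL_k$.
\end{proof}

\subsection{The iteration}

Fix a scheme with $k\le N$, and put $q_0=0$, $q_{k+1}=1$. A step $j\le k$ with $q_j=q_{j-1}$ can be deleted without changing the value, so we assume that there is none. Write $\alpha_j=\sqrt{q_j-q_{j-1}}$ and $b_j=b_j(q)$. Start from $\bx_0=0$, where the gradient vanishes. For $j=1,\dots,k$:
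\begin{enumerate}
\item Draw $\bM_j\in\R^N$ with conditionally independent coordinates. Coordinate $i$ follows the conditional law of $M_j$ given $(M_1,g_1,\dots,M_{j-1},g_{j-1})$, evaluated at the $i$-th coordinates of the earlier vectors.
\item By Gram--Schmidt, extend $\be_1,\dots,\be_{j-1}$ to an orthonormal family $\be_1,\dots,\be_j$ whose span $S_j$ contains $\bM_j$, with $\<\bM_j,\be_j\>_N\ge0$. Let $P_j$ be the projection onto $S_j$, and set $\bx_j=\bx_{j-1}+\alpha_j\be_j$.
\item Evaluate $\nabla H_N(\bx_j)$, draw a fresh $\bze_j\sim\normal(0,I_N)$, and set
\[
\bg_j=b_j^{-1}P_j^\perp\big(\nabla H_N(\bx_j)-\nabla H_N(\bx_{j-1})\big)+P_j\bze_j.
\]
\end{enumerate}
The output is $\bs=\bM_{k+1}$, drawn as in step 1. It lies in $\Sigma_N$, so no rounding is needed.

\begin{proposition}\label{prop:value}
The output satisfies $\E|H_N(\bs)/N-\cuE(q)|\le C\sqrt{k/N}$. If $\alpha_{j+1}\le2\alpha_j$ for $1\le j\le k$, then also $|\E H_N(\bs)/N-\cuE(q)|\le Ck/N$.
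\end{proposition}

\section{Proof of Theorem \ref{thm:exact}}\label{sec:exact}

Part $(a)$ follows from Propositions \ref{prop:dual} and \ref{prop:value}. We prove the latter proposition and then part $(b)$. Throughout this section, $H=H_N$.

\subsection{Gaussian conditioning}

For a subspace $S\subseteq\R^N$ with projection $P$, define
\[
H^S(\bx)=H(P\bx)+\<\nabla H(P\bx),P^\perp\bx\>.
\]
This function determines $H$ and $\nabla H$ on $S$, and $H^{\{0\}}=0$. In a basis adapted to $S$, it collects the monomials of degree at most one in the coordinates of $S^\perp$. So for $S\subseteq S'$ the processes $H^S$, $H^{S'}-H^S$ and $H-H^{S'}$ are independent. Let $P'$ project onto $S'$. Directly from the definition,
\begin{equation}\label{eq:incr}
H^{S'}(\bx)-H^S(\bx)=R(P'\bx)+\<\bF(P'\bx),\bx\>,
\end{equation}
where, for $\by\in S'$,
\[
R(\by)=H(\by)-H^S(\by),\qquad\bF(\by)=P'^\perp\big(\nabla H(\by)-\nabla H(P\by)\big).
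\]
Both are linear functions of $H^{S'}-H^S$. Differentiating the covariance of $H$ gives
\begin{align}
{\rm Var}\,R(\by)&\le N\big(\xi(\|\by\|_N^2)-\xi(\|P\by\|_N^2)\big),\label{eq:varR}\\
\bF(\by)&\sim\normal\Big(0,\big(\xi'(\|\by\|_N^2)-\xi'(\|P\by\|_N^2)\big)P'^\perp\Big),\label{eq:lawF}\\
\E[H(\bx)\bF(\by)]&=\big(\xi'(\<\bx,\by\>_N)-\xi'(\<\bx,P\by\>_N)\big)P'^\perp\bx.\label{eq:covF}
\end{align}

Now let $\{0\}=S_0\subseteq S_1\subseteq\cdots$ be chosen adaptively, with $S_j$ a function of $H^{S_1},\dots,H^{S_{j-1}}$ and of independent randomness. We call this information, including the randomness used so far, the \emph{past} at step $j$. By induction and the independence above, the conditional law of $(H^{S_j}-H^{S_{j-1}},H-H^{S_j})$ given the past is the same as for deterministic subspaces. We write $R_j,\bF_j$ for the functions attached to $S_{j-1}\subseteq S_j$.

\subsection{Value achieved by the algorithm}

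\begin{proof}[Proof of Proposition \ref{prop:value}]
We have $P_{j-1}\bx_j=\bx_{j-1}$ and $\|\bx_j\|_N^2=q_j$. Thus $\bg_j=\bF_j(\bx_j)/b_j+P_j\bze_j$. By \eqref{eq:lawF}, it is standard normal and independent of the past. Consequently the $N$ coordinates of $(\bM_1,\bg_1,\dots,\bg_k,\bs)$ are exactly i.i.d.\ copies of $(M_1,g_1,\dots,g_k,\sigma)$.

These vectors depend on $H$ only through the $\bF_j(\bx_j)$. Regress each increment $H^{S_j}-H^{S_{j-1}}$ on $\bF_j(\bx_j)$, using \eqref{eq:lawF} and \eqref{eq:covF}. It follows that, given all the $\bM_j$ and $\bg_j$, the variable $H(\bs)/N$ is Gaussian with variance at most $\xi(1)/N$ and mean
\[
A=\sum_{j=1}^k\beta_j\<P_j^\perp\bs,\bg_j\>_N,\qquad\beta_j=\frac{\xi'(\<\bs,\bx_j\>_N)-\xi'(\<\bs,\bx_{j-1}\>_N)}{b_j}.
\]
It remains to compare $A$ with $\cuE(q)=b\cdot\rho$.

\medskip\noindent\emph{The coordinates of the output.}
Let $z=(\<\bs,\be_i\>_N)_{i\le k}$ and $\alpha=(\alpha_i)_{i\le k}$. Put $\bD_j=\bM_j-\bM_{j-1}$, with $\bM_0=0$. Given the vectors up to $\bM_i$, the coordinates of $\bs-\bM_i$ are independent and centered, with variance at most one. Hence $\<\bs-\bM_i,\be_i\>_N$ has mean zero and variance at most $1/N$. By orthogonality of martingale increments,
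\begin{equation}\label{eq:proj}
\sum_{j=1}^k\E\|P_j\bD_{j+1}\|_N^2=\sum_{i=1}^k\E\<\bs-\bM_i,\be_i\>_N^2\le\frac kN.
\end{equation}
Write $z_i-\alpha_i=\theta_i+\<\bs-\bM_i,\be_i\>_N$, where $\theta_i=\|P_{i-1}^\perp\bD_i\|_N-\alpha_i$. We have
\[
|\theta_i|\le\|P_{i-1}\bD_i\|_N+\alpha_i^{-1}\big|\|\bD_i\|_N^2-\alpha_i^2\big|.
\]
The variable $\|\bD_i\|_N^2$ has mean $\alpha_i^2$ and variance at most $4\alpha_i^2/N$, so $\E|\theta|^2\le10k/N$. Expanding $(\alpha_i+\theta_i)^2$ gives $2\alpha_i\E\theta_i=-\E\theta_i^2-\E\|P_{i-1}\bD_i\|_N^2$. Therefore
\begin{equation}\label{eq:z}
\E|z-\alpha|^2\le\frac{Ck}N,\qquad\sum_i\alpha_i|\E z_i-\alpha_i|\le\frac{Ck}N.
\end{equation}

\medskip\noindent\emph{The coefficients $\beta_j$.}
Let $\phi(z)=(\sqrt p\,c_pz^{\otimes(p-1)})_{p\ge2}$, so that $\<\phi(z),\phi(z')\>=\xi'(z\cdot z')$. The map $\phi$ and its first two derivatives are bounded by $C$ on the unit ball of $\R^k$. Put $\alpha^{(j)}=(\alpha_1,\dots,\alpha_j,0,\dots,0)$. The vectors $(\phi(\alpha^{(j)})-\phi(\alpha^{(j-1)}))/b_j$ are orthonormal, and the $\beta_j$ are the components of $\phi(z)$ along them. So $\beta=\beta(z)$ and its first two derivatives are bounded by $C$, and $\beta(\alpha)=b$.

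\medskip\noindent\emph{The scalar products.}
Since $P_j^\perp\bs=P_j^\perp(\bs-\bM_j)$, we can write $\<P_j^\perp\bs,\bg_j\>_N=\rho_j+\nu_j-\omega_j$ with
\[
\nu_j=\<\bs-\bM_j,\bg_j\>_N-\rho_j-\<\bs-\bM_{j+1},P_j\bg_j\>_N,\qquad\omega_j=\<P_j\bD_{j+1},P_j\bg_j\>_N.
\]
By independence of the coordinates and the martingale property, $\E\nu_j=0$ and $\E\nu_j^2\le C/N$. The variable $N\|P_j\bg_j\|_N^2$ is chi-square with $j$ degrees of freedom. The expected maximum of these variables is at most $k+(\sum_j2j)^{1/2}\le3k$. By \eqref{eq:proj} and Cauchy--Schwarz, $\E|\omega|\le Ck/N$.

\medskip\noindent\emph{Conclusion.}
We have
\begin{equation}\label{eq:A}
A-b\cdot\rho=(\beta(z)-b)\cdot\rho+b\cdot\nu+(\beta(z)-b)\cdot\nu-\beta(z)\cdot\omega.
\end{equation}
The first two terms are $O(\sqrt{k/N})$ in $L^1$, and the last two are $O(k/N)$. This proves the first claim.

For the second claim, note that $b\cdot\nu$ is centered. By Taylor's formula and \eqref{eq:z}, it suffices to show that $\lambda=\nabla(\beta\cdot\rho)(\alpha)$ satisfies $|\lambda_i|\le C\alpha_i$. Explicitly,
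\[
\lambda_i=\alpha_i\Big[\frac{\rho_i}{b_i}\xi''(q_i)+\sum_{j>i}\frac{\rho_j}{b_j}\big(\xi''(q_j)-\xi''(q_{j-1})\big)\Big].
\]
Here $|\rho_j|=|\E(M_{j+1}-M_j)g_j|\le\alpha_{j+1}\le2\alpha_j$. Also $b_j^2\ge\frac12\alpha_j^2\xi''(q_j/2)\ge c\alpha_j^2\xi''(q_j)$, because $\xi''(t/2)/\xi''(t)$ is bounded below on $(0,1]$. Thus $|\rho_j|/b_j\le C\xi''(q_j)^{-1/2}$. Since $(y-x)/\sqrt y\le2(\sqrt y-\sqrt x)$ for $0\le x\le y$, the sum telescopes and the bracket is bounded.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm:exact}$(b)$]
Put $Q=kd$, $\vartheta=Q/N$ and $\Lambda=\vartheta^{-1/2}$. Choose orthonormal vectors $\be_1,\dots,\be_Q$ round by round, so that $S_j={\rm span}(\be_i:i\le jd)$ contains the queries of the first $j$ rounds. Then $S_j$ is determined by the past at step $j$, and $\bs$ by the past at step $k+1$.

Let $\cN$ be the set of points of $(\vartheta/\sqrt Q)\mathbb Z^Q$ in the unit ball of $\R^Q$. By a volume bound, $\log|\cN|\le Q\log(C/\vartheta)$. Fix $z\in\cN$ and set
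\[
\by_j=\sum_{i\le jd}z_i\be_i,\qquad t_j=\|\by_j\|_N^2,\qquad\bZ_j=\bF_j(\by_j)+b_j(t)P_j\bze_j,
\]
with fresh standard normal vectors $\bze_j$. The vector $t\in\cT_k$ is deterministic. Given the past at step $j$, the vector $\by_j$ is known and $\bZ_j\sim\normal(0,b_j(t)^2I_N)$. Take $a=a(t)$ from Proposition \ref{prop:dual}, and define
\[
\bX_j=\sum_{l<j}(a_l\by_l+\bZ_l),\qquad U_j=\frac1N\sum_{i=1}^N\Phi_j(X_{j,i})-\frac12\sum_{l<j}a_lt_l.
\]
Applying \eqref{eq:rec} to each coordinate shows that $(U_j)$ is a supermartingale, with $U_1=\Phi_1(0)$. Since $\Phi_{j+1}$ is $1$-Lipschitz, Gaussian concentration shows that its $j$-th centered increment is conditionally subgaussian with variance proxy $b_j(t)^2/N$.

Hence the first of the four variables
\begin{equation}\label{eq:four}
U_{k+1}-\Phi_1(0),\qquad\frac1N\sum_jR_j(\by_j),\qquad\Big\|\sum_j\bZ_j\Big\|_N-\sqrt T,\qquad\Big\|\sum_jb_j(t)P_j\bze_j\Big\|_N-\sqrt{T\vartheta}
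\end{equation}
exceeds $x>0$ with probability at most $e^{-cNx^2}$. The same holds for the second by \eqref{eq:varR}, and for the last two by concentration of Gaussian norms. For the last one, note that given the subspaces the vector has covariance at most $TP_k$. Let $W$ be the largest positive part of the variables \eqref{eq:four} over all $z\in\cN$. A union bound gives $\E W\le C\sqrt{\vartheta\log(e/\vartheta)}$.

Now let $z\in\cN$ be obtained by rounding each $\<\bs,\be_i\>_N$ toward zero, and put $\bs'=\by_k+P_k^\perp\bs$. Then $\|\bs'\|_N\le1$, $\|\bs-\bs'\|_N\le\vartheta$ and $P_j\bs'=\by_j$. Summing \eqref{eq:incr} and using the last three variables in \eqref{eq:four}, we get
\[
\frac{H^{S_k}(\bs')}N\le\Big\<\sum_j\bZ_j,\bs\Big\>_N+C\sqrt\vartheta+3W.
\]
Since $\<\by_j,\bs\>_N\ge t_j-\vartheta$ and $\bs\in[-1,1]^N$,
\[
\Big\<\sum_j\bZ_j,\bs\Big\>_N\le\<\bX_{k+1},\bs\>_N-\sum_ja_jt_j+\Lambda\vartheta\le U_{k+1}-\frac12\sum_ja_jt_j+\Lambda\vartheta\le\Par_k(t,a)+W+\Lambda\vartheta.
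\]
By the choice of $a$, we conclude that $H^{S_k}(\bs')/N\le\ALG_k+C\sqrt\vartheta+4W$.

Two errors remain. Given the past at step $k+1$, $(H-H^{S_k})(\bs')/N$ is a centered Gaussian with variance at most $\xi(1)/N$. Also $|H(\bs)-H(\bs')|/N\le\vartheta L$, where $L$ is the supremum of $\|\nabla H\|_N$ on the unit ball. The injective norm of $\bG^{(p)}$ has mean at most $Cp\sqrt N$, so $\E L\le C\sum_pp^2|c_p|\le C$. Taking expectations completes the proof.
\end{proof}

\section{Analysis of the variational principle}\label{sec:var}

\subsection{Stochastic control}

From now on we use the time variable $s=\xi'(t)\in[0,T]$, keeping the letters $\gamma$ and $\Phi$. Then
\[
\partial_s\Phi+\tfrac12\big(\Phi_{xx}+\gamma\Phi_x^2\big)=0,\qquad\Phi(T,x)=|x|,\qquad\Par(\gamma)=\Phi(0,0)-\frac12\int_0^Tr\gamma\,\de s.
\]
Let $\cuB\subseteq\cuL$ be the set of non-negative functions of bounded variation on $[0,T]$. We use the following facts from \cite[Proposition 6.1, Lemmas 6.2, 6.4, 6.5 and Proposition 6.8]{AMS21}.

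The functional $\Par$ is Lipschitz for the $L^1(\de s)$ norm, in which $\cuB$ is dense in $\cuL$. For $\gamma\in\cuB$, the function $\Phi$ is continuous, and it is even, convex and $1$-Lipschitz in $x$. Its space derivatives, and their weak time derivatives, are bounded away from $s=T$. The equation
\[
\de X_s=\gamma(s)\Phi_x(s,X_s)\,\de s+\de B_s,\qquad X_0=0,
\]
has a unique strong solution. Put
\[
M^\gamma(s)=\Phi_x(s,X_s),\qquad u_s=\Phi_{xx}(s,X_s),\qquad v_s=\Phi_{xxx}(s,X_s),\qquad q_\gamma(s)=\E M^\gamma(s)^2.
\]
It\^o's formula and the differentiated PDE give, for $s<T$,
\begin{equation}\label{eq:ito}
\de M^\gamma=u\,\de B,\qquad\de u=-\gamma u^2\,\de s+v\,\de B.
\end{equation}
By Girsanov's theorem $X_T\ne0$ almost surely, so $M^\gamma(s)\to M^\gamma(T)={\rm sign}(X_T)$ as $s\to T$. Thus $q_\gamma$ is continuous and non-decreasing, with $q_\gamma(0)=0$ and $q_\gamma(T)=1$. Finally, for $\gamma,\tilde\gamma\in\cuB$,
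\begin{equation}\label{eq:deriv}
\frac{\de}{\de\lambda}\Par\big(\gamma+\lambda(\tilde\gamma-\gamma)\big)\Big|_{\lambda=0+}=\frac12\int_0^T(\tilde\gamma-\gamma)(q_\gamma-r)\,\de s.
\end{equation}
This is stated in \cite{AMS21} for directions that vanish near $T$. The general case follows by truncation, since $\Par$ is Lipschitz.

We need weak duality with a remainder. For $|z|\le1$, let $\Phi^*(s,z)=\inf_x\{\Phi(s,x)-xz\}$. Since $\Phi(s,x)\ge|x|$, we have $0\le\Phi^*(s,z)\le\Phi(s,0)$. For $\gamma\in\cuB$ and an admissible martingale $M$, define
\[
\Gamma(s)=\E\big[\Phi^*(s,M(s))+M(s)B_s\big]+\frac12\int_0^s\gamma q.
\]
For a random variable $Y$, also put
\[
\mathcal D_s(Y)=\E\big[\Phi(s,Y)-M(s)Y-\Phi^*(s,M(s))\big]\ge0.
\]
Minimizing over a large compact interval shows that $\mathcal D_s(y)$ can be made arbitrarily small with $y$ a bounded function of $M(s)$.

\begin{lemma}\label{lem:weak}
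Let $0\le a<b\le T$, let $y$ be a bounded function of $M(a)$, and let $Y=y+B_b-B_a+\int_a^b\gamma M$. Then
\begin{equation}\label{eq:rem}
\mathcal D_b(Y)\le\Gamma(a)-\Gamma(b)+\mathcal D_a(y).
\end{equation}
Consequently $\Gamma$ is non-increasing, and
\begin{equation}\label{eq:weak}
\E[M(T)B_T]+\frac12\int_0^T\gamma(q-r)\le\Par(\gamma)-\big(\Gamma(0)-\Gamma(T)\big)\le\Par(\gamma).
\end{equation}
For $M=M^\gamma$, the left side of \eqref{eq:weak} equals $\Par(\gamma)$.
\end{lemma}

\begin{proof}
Along the path from $y$ to $Y$, the drift of $\Phi$ is $\gamma(M\Phi_x-\Phi_x^2/2)\le\gamma M^2/2$. Hence $\E\Phi(b,Y)\le\E\Phi(a,y)+\frac12\int_a^b\gamma q$. By the martingale property,
\[
\E[M(b)Y]=\E[M(a)y]+\E[M(b)B_b-M(a)B_a]+\int_a^b\gamma q.
\]
Subtracting gives \eqref{eq:rem}, and hence the monotonicity of $\Gamma$. Then \eqref{eq:weak} follows from $\Gamma(0)\le\Phi(0,0)$ and $\Phi^*(T,\cdot)=0$. For $M=M^\gamma$, take $a=0$, $b=T$, $y=0$. The bound on the drift is then an equality, and $M(T)Y=|X_T|=\Phi(T,Y)$. This gives the last claim.
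\end{proof}

By density, the left side of \eqref{eq:weak} is at most $\Par(\gamma)$ for all $\gamma\in\cuL$. The choice $M\equiv1$ shows that $\Par\ge0$, and that
\begin{equation}\label{eq:mass}
\int_0^{T-\eta}\gamma\,\de s\le\frac{C\,\Par(\gamma)}\eta\qquad(0<\eta<T).
\end{equation}

\subsection{Regular times}

Along a minimizing sequence we control only the mass \eqref{eq:mass}. This is enough for uniform estimates at most times.

\begin{definition}
Let $K\ge1$. A time $s\in(1/K,T-1/K)$ is \emph{$K$-regular} for $\gamma\in\cuB$ if $\int_0^s\gamma\le K$ and $\int_{s-h}^{s+h}\gamma\le Kh$ for all $h\le1/K$.
\end{definition}

Apply \eqref{eq:mass} with $\eta=K^{-1/2}$, and the Hardy--Littlewood maximal inequality to $\gamma\mathbf 1_{[0,T-\eta]}$. This shows that, whenever $\Par(\gamma)\le\ALG+1$,
\begin{equation}\label{eq:most}
{\rm Leb}\{s\in[0,T]:s\text{ is not $K$-regular}\}\le CK^{-1/2}.
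\end{equation}

\begin{lemma}\label{lem:reg}
There is $A=A(K)$ such that the following hold whenever $s$ is $K$-regular for $\gamma\in\cuB$.
\begin{itemize}
\item[$(a)$] $0\le\Phi_{xx}(s,x)\le A$ and $|\Phi_{xx}(s,x)-\Phi_{xx}(s,x')|\le A|x-x'|^{1/2}$.
\item[$(b)$] Let $0<h\le1/K$. If $M$ is admissible and $\Gamma(s-h)-\Gamma(s)\le h^{3/2}$, then $q$ is within $Ah^{5/4}$ of an affine function on $[s-h,s]$. Also
\[
\big|q_\gamma(s)-q_\gamma(s-h)-h\,\E u_s^2\big|\le Ah^{5/4}.
\]
\item[$(c)$] If $q_\gamma(s)\ge\delta>0$, then $\E v_s^2\ge c(\xi,K,\delta)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof constants may depend on $K$. Let $p_h$ be the $\normal(0,h)$ density.

$(a)$ Put $f_h=p_h*\Phi_{xx}(s+h,\cdot)$, so that $f_0=\Phi_{xx}(s,\cdot)$. The PDE gives
\[
f_h=f_{1/K}+\int_h^{1/K}\gamma(s+z)\,I_z\,\de z,\qquad I_z=p_z'*(\Phi_x\Phi_{xx})(s+z,\cdot).
\]
Since $|\Phi_x|\le1$, both $f_{1/K}$ and its derivative are bounded by $C$. We have $|\Phi_x\Phi_{xx}|\le\Phi_{xx}$, $|p_z'|\le Cz^{-1/2}p_{2z}$ and $|p_z''|\le Cz^{-1}p_{2z}$. As $p_{2z}=p_z*p_z$, it follows that
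\[
\|I_z\|_\infty\le Cz^{-1/2}\|f_z\|_\infty,\qquad\|I_z'\|_\infty\le Cz^{-1}\|f_z\|_\infty.
\]
Summing the regularity condition over dyadic scales gives $\int_0^{1/K}\gamma(s+z)z^{-3/4}\de z\le C$. Gronwall's inequality now yields $\|f_h\|_\infty\le C$ for $0\le h\le1/K$. By interpolation, the $\frac12$-H\"older seminorm of $I_z$ is at most $Cz^{-3/4}$. Integrating proves the claim.

\medskip
$(b)$ Use \eqref{eq:rem} with $a=s-h$, $b=s$ and $\mathcal D_a(y)\le h^{3/2}$. Because $\Phi_{xx}(s,\cdot)\le C$, we have
\[
\Phi(s,Y)-zY-\Phi^*(s,z)\ge c\,(\Phi_x(s,Y)-z)^2.
\]
Hence $\E(M(s)-\Phi_x(s,Y))^2\le Ch^{3/2}$. Moreover $|Y-y-(B_s-B_a)|\le Kh$. By $(a)$,
\[
M(s)=\Phi_x(s,y)+\Phi_{xx}(s,y)(B_s-B_a)+O_{L^2}(h^{3/4}).
\]
Taking conditional expectations gives, for $z\in[a,s]$,
\[
M(z)-M(a)=\Phi_{xx}(s,y)(B_z-B_a)+O_{L^2}(h^{3/4}).
\]
Therefore $q(z)-q(a)=(z-a)\E\Phi_{xx}(s,y)^2+O(h^{5/4})$. For $M^\gamma$, the same expansion holds with $y=X_a$ and $Y=X_s$, because $M^\gamma(s)=\Phi_x(s,X_s)$ exactly. In that case $\E\Phi_{xx}(s,y)^2=\E u_s^2+O(h^{1/4})$ by $(a)$.

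\medskip
$(c)$ We first bound the law of $X_s$ from below. Let $\tilde p_h(x)=p_h(x)e^{-2K|x|}$, and let $2h\le1/K$. The drift $\ell$ accumulated by $X$ on $[s-2h,s-h]$ satisfies $|\ell|\le2Kh$, so
\[
\tilde p_h(x+\ell)\ge p_h(x)e^{-4K|x|-6K^2h}.
\]
The identity $p_h(x-y)p_h(x)=p_{2h}(y)p_{h/2}(x-y/2)$ and Jensen's inequality give
\[
\int p_h(x-y)p_h(x)e^{-4K|x|}\,\de x\ge\tilde p_{2h}(y)e^{-4K\sqrt h}.
\]
Hence $\E\tilde p_h(X_{s-h}-x)\ge e^{-C\sqrt h}\,\E\tilde p_{2h}(X_{s-2h}-x)$ for every $x$. Iterate this over $h=2^{-i}/K$, and use $|X_z|\le|B_z|+K$ for $z\le s$. For all such $h$ and all $|x|\le R$, we get $\E\tilde p_h(X_{s-h}-x)\ge c(R)$. Letting $h\to0$ shows that the law of $X_s$ dominates $c(R)$ times Lebesgue measure on $[-R,R]$.

Choose $R_0=R_0(\xi,K,\delta)$ with $\mathbb P(|X_s|>R_0)\le\delta/2$. Then $\Phi_x(s,R_0)\ge\sqrt{\delta/2}$, while $\Phi_x(s,0)=0$ and $\Phi_x\le1$. Put $R=2R_0/\sqrt{\delta/2}$. By the mean value theorem, $\Phi_{xx}(s,\cdot)$ takes on $[0,R]$ a value at least $2/R$ and a value at most $1/R$. Thus $\int_0^R\Phi_{xxx}(s,x)^2\de x\ge R^{-3}$, and $\E v_s^2\ge c(R)R^{-3}$.
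\end{proof}

\subsection{A minimizing sequence and proof of Proposition \ref{prop:gamma}}

For a sequence $\gamma_m\in\cuB$, write $q_m=q_{\gamma_m}$, and let $w_m(s)=\E u_s$ be computed with $\gamma_m$. By \eqref{eq:ito},
\begin{equation}\label{eq:w}
\int_a^bw_m=\E\big[M^{\gamma_m}(T)(B_b-B_a)\big]\le\sqrt{(b-a)(q_m(b)-q_m(a))}.
\end{equation}

\begin{proposition}\label{prop:w}
There are $\gamma_m\in\cuB$ and a non-increasing $w\in L^2(0,T)$, with $0\le w(s)\le s^{-1/2}$, such that:
\begin{itemize}
\item[$(a)$] $\Par(\gamma_m)\to\ALG$, $q_m\to r$ uniformly, and $w_m\to w$ pointwise on $(0,T)$ and in $L^1$.
\item[$(b)$] $\int_0^Tw=\ALG$. Along every minimizing sequence in $\cuL$, the measures $\gamma(s)\de s$ converge vaguely on $(0,T)$ to $\mu=-\de w/r'$.
\item[$(c)$] The pointwise derivative satisfies $w'<0$ almost everywhere.
\end{itemize}
\end{proposition}

\begin{proof}
$(a)$ Let $\gamma_m$ minimize $\Par(\gamma)+\frac1{4m}\int\gamma^2$ over the functions $0\le\gamma\le m$ of total variation at most $2m$. This set is convex and compact in $L^1$. By \eqref{eq:deriv}, every $\tilde\gamma$ in it satisfies
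\[
\int(\tilde\gamma-\gamma_m)\big(q_m-r+\gamma_m/m\big)\ge0.
\]
The function $\tilde\gamma=m(r-q_m)_+$ belongs to the set. For this choice the integrand equals $-\gamma_m(q_m-r)_+-(\tilde\gamma-\gamma_m)^2/m$. Hence $\gamma_m=m(r-q_m)_+$ almost everywhere.

Next we adapt an argument from the proof of \cite[Theorem 5]{AMS21}. On a component of $\{q_m>r\}$ we have $\gamma_m=0$. There $u$ is a martingale by \eqref{eq:ito}, so $q_m'=\E u^2$ is non-decreasing. Thus $q_m-r$ is convex on this interval and vanishes at both ends, which is impossible. So $q_m\le r$ everywhere, and Lemma \ref{lem:weak} gives
\begin{equation}\label{eq:wlower}
\int_0^Tw_m=\Par(\gamma_m)+\frac12\int\gamma_m(r-q_m)\ge\ALG.
\end{equation}

Each $\gamma\in\cuB$ is a competitor for large $m$, so the penalized minimum tends to $\ALG$. It follows that $\Par(\gamma_m)\to\ALG$ and $m\int(r-q_m)^2=\frac1m\int\gamma_m^2\to0$. The $q_m$ are monotone, with the same endpoint values as the continuous function $r$. Therefore $q_m\to r$ uniformly.

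By \eqref{eq:ito}, $w_m$ is non-increasing and $\int w_m^2\le\int\E u^2=1$. So $0\le w_m(s)\le s^{-1/2}$. Helly's theorem gives a pointwise limit $w$ along a subsequence. The convergence holds in $L^1$ by domination, and $w\in L^2$ by Fatou's lemma.

\medskip
$(b)$ Let $\psi\in C_c^\infty(0,T)$ and $\theta(s)=s+\lambda\psi(s)$, with $|\lambda|$ small. Extend $B$ beyond $T$. For $h>0$, define an admissible martingale by
\[
\tilde M(\theta(s))=M^{\gamma_m}\big((s+h)\wedge T\big),\qquad\tilde B_{\theta(s)}=\int_0^s\sqrt{\theta'(z)}\,\de B_{z+h}.
\]
For large $m$, we have $\E\tilde M(\theta(s))^2\ge r(s)$ for all $s$. Also $\E[\tilde M(T)\tilde B_T]=\int_0^{T-h}\sqrt{\theta'(z)}\,w_m(z+h)\,\de z$. Apply \eqref{eq:weak}, and let $m\to\infty$ and then $h\to0$. For every $\gamma\in\cuL$, we obtain
\[
\int_0^Tw\sqrt{\theta'}\,\de s+\frac12\int_0^T(r\circ\theta^{-1}-r)\,\gamma\,\de s\le\Par(\gamma).
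\]
The case $\lambda=0$ and \eqref{eq:wlower} give $\int w=\ALG$.

By \eqref{eq:mass}, any minimizing sequence is vaguely precompact on $(0,T)$. For a limit point $\mu$,
\[
\int_0^Tw\sqrt{\theta'}\,\de s+\frac12\int(r\circ\theta^{-1}-r)\,\de\mu\le\ALG,
\]
with equality at $\lambda=0$. Differentiating in $\lambda$ gives $\int w\psi'\,\de s=\int\psi r'\,\de\mu$. Hence $r'\mu=-\de w$, and the limit point is unique.

\medskip
$(c)$ Fix $K$, and let $\cR_m$ be the set of $K$-regular times for $\gamma_m$. Take $A$ from Lemma \ref{lem:reg}. Choose a convex $F\in C^2([0,\infty))$ with $F(x)=x^2$ on $[0,A]$ and $0\le F'\le A'$, for some constant $A'$. Put $J_m(s)=\E F(u_s)-A'w_m(s)$, so that $-A's^{-1/2}\le J_m(s)\le0$. For large $m$, we have $q_m\ge r(1/K)/2$ on $\cR_m$. By \eqref{eq:ito} and parts $(a)$ and $(c)$ of Lemma \ref{lem:reg},
\[
J_m'=\tfrac12\E[F''(u)v^2]+\gamma_m\E\big[(A'-F'(u))u^2\big]\ge c_K\mathbf 1_{\cR_m},
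\]
with $c_K>0$ independent of $m$. Along a subsequence, $J_m\to J$ pointwise and $\mathbf 1_{\cR_m}\to\chi$ weakly in $L^2$. Then $J$ is non-decreasing and $J'\ge c_K\chi$ almost everywhere.

For $s\in\cR_m$ we have $J_m(s)+A'w_m(s)=\E u_s^2$, and Lemma \ref{lem:reg}$(b)$ gives
\[
\Big|\E u_s^2-\frac{r(s)-r(s-h)}h\Big|\le Ah^{1/4}+\frac{2\|q_m-r\|_\infty}h.
\]
Letting $m\to\infty$ and then $h\to0$, we see that $\sup_{\cR_m}|J_m+A'w_m-r'|\to0$. By bounded convergence on $[1/K,T-1/K]$, this implies $\int\chi\,|J+A'w-r'|=0$. So $J+A'w=r'$ almost everywhere on $\{\chi>0\}$. The derivatives of the two sides then agree almost everywhere on this set as well. There,
\[
-A'w'=J'-r''\ge c_K\chi>0.
\]
By \eqref{eq:most}, the set $\{\chi>0\}$ has measure at least $\int\chi\ge T-CK^{-1/2}$. Let $K\to\infty$.
\end{proof}

The change of variables $s=\xi'(t)$ maps $\gamma\,\de t$ to $r'\gamma\,\de s$. Proposition \ref{prop:gamma} follows, with $\gamma_*(t)=-\xi''(t)w'(\xi'(t))$. In particular
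\begin{equation}\label{eq:kappa}
\kappa=\frac12\Big(\int_0^T\sqrt{-w'(s)}\,\de s\Big)^2>0.
\end{equation}

\section{Proof of Theorem \ref{thm:rate}}\label{sec:rate}

A scheme lags one step behind the continuous problem: the martingale must reach second moment $t_j$ before the Gaussian increment of variance $\xi'(t_j)-\xi'(t_{j-1})$ is seen. We show that steps of length $\delta(s)$ cost about $\frac12\int\delta\,|w'|$. The number of steps is $\int1/\delta$, and optimizing $\delta$ leads to \eqref{eq:kappa}.

\subsection{The upper bound}

Let $n=k+1$ and fix a grid $0=s_0<\dots<s_n=T$. Put $b_j=\sqrt{s_j-s_{j-1}}$ and $b_0=0$. Choose times $s_j^m$ with $q_m(s_j^m)=r(s_j)$ and $s_n^m=T$. Then $s_j^m\to s_j$.

Define a scheme as follows. The sign is $\sigma=M^{\gamma_m}(T)$, the $\sigma$-algebra $\cF_j$ is generated by $B$ up to time $s_j^m$, and $g_j$ is the normalized increment of $B$ on $[s_j^m,s_{j+1}^m]$. This scheme has $q_j=r(s_j)$. By \eqref{eq:w}, $\rho_j\to b_{j+1}^{-1}\int_{s_j}^{s_{j+1}}w$ as $m\to\infty$. Since $\int w=\ALG$, its value tends to $\ALG-\mathcal L$, where
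\begin{equation}\label{eq:loss}
\mathcal L=\sum_{j=1}^n\Big(1-\frac{b_{j-1}}{b_j}\Big)\int_{s_{j-1}}^{s_j}w.
\end{equation}
By Proposition \ref{prop:dual}, $\ALG-\ALG_k\le\mathcal L$.

First take $s_j=\xi'(j/n)$. Then $b_j$ is non-decreasing, and \eqref{eq:w} gives $\int_{s_{j-1}}^{s_j}w\le b_j/\sqrt n$. Therefore
\begin{equation}\label{eq:unif}
\mathcal L\le\frac{b_n}{\sqrt n}\le\frac{\sqrt{\xi''(1)}}{k+1}.
\end{equation}

For the sharp constant, put $\varphi_0(s)=(s(T-s))^{2/3}$. Let $\varphi=\psi\varphi_0$, with $\psi$ smooth and positive on $[0,T]$, normalized so that $\int_0^T1/\varphi=1$. Let $\theta:[0,1]\to[0,T]$ be the inverse of $s\mapsto\int_0^s1/\varphi$, and take $s_j=\theta(j/n)$. With constants depending on $\psi$,
\[
\theta(x)\big(T-\theta(x)\big)\asymp(x(1-x))^3,\qquad\theta'(x)\asymp(x(1-x))^2,\qquad\frac{\theta''(x)}{\theta'(x)}=\varphi'(\theta(x))=O\Big(\frac1{x(1-x)}\Big).
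\]
Let $f_n=n(1-b_{j-1}/b_j)$ on $(s_{j-1},s_j]$. Since $b_j^2=\int_{(j-1)/n}^{j/n}\theta'$, we have $f_n\to\varphi'/2$ pointwise on $(0,T)$.

Moreover $|f_n(\theta(x))|\le C/(x(1-x))$. For $3\le j\le n-1$, this follows from the bound on $\theta''/\theta'$. For $j\in\{1,2,n\}$, it holds because $b_{j-1}/b_j$ is bounded and $x(1-x)\le2/n$. Thus $|f_n(s)|\le C(s(T-s))^{-1/3}$, which is in $L^2$. Dominated convergence and integration by parts give
\[
n\mathcal L=\int f_nw\longrightarrow\frac12\int w\varphi'=\frac12\int\varphi\,(-\de w)<\infty.
\]
The boundary terms vanish because $w(s)\le s^{-1/2}$. By Cauchy--Schwarz, $\sqrt{-w'}$ is integrable, so $\kappa<\infty$. Removing the normalization of $\varphi$, we have shown that
\[
\limsup_{k\to\infty}k(\ALG-\ALG_k)\le\frac12\int\varphi\,(-\de w)\int\frac{\de s}\varphi.
\]

The measures $\varphi_0(-\de w)$ and $\de s/\varphi_0$ are finite. By approximation, the last bound therefore holds for every Borel $\psi$ bounded away from $0$ and $\infty$. Let $\psi$ be $1/(\varphi_0\sqrt{-w'})$ truncated to $[\eta,1/\eta]$, except that $\psi=\eta$ on a null set carrying the singular part of $\de w$. Each of the two integrals is then at most $\int\sqrt{-w'}+C\eta$. Letting $\eta\to0$ gives the upper bound $\kappa$.

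\subsection{The lower bound}

Take a $k$-step scheme and write its value as $\ALG-\ell$. Apply Lemma \ref{lem:embed} with $t=q$. We get an admissible martingale and a grid $0=s_0\le\dots\le s_{k+1}=T$ such that $\Delta(s):=q(s)-r(s)$ satisfies
\begin{equation}\label{eq:lag}
\Delta(s)\ge r(s_j)-r(s)\ge0\qquad\text{for }s\in[s_{j-1},s_j).
\end{equation}
By \eqref{eq:weak}, $\ell\ge0$. This proves $\ALG_k\le\ALG$.

From now on, choose the scheme with $\ell\le\ALG-\ALG_k+k^{-2}$, so that $\ell\le C/k$. Apply \eqref{eq:weak} to $\gamma_m$ and let $m\to\infty$. The left-continuous version of $\Delta$ is non-negative and lower semicontinuous, and it equals $\Delta$ almost everywhere. Proposition \ref{prop:w}$(b)$ therefore gives
\begin{equation}\label{eq:price}
\int_0^T\Delta\,\frac{-w'}{r'}\,\de s\le2\ell.
\end{equation}
Let $\delta(s)$ be the length of the grid interval containing $s$, so that $\int_0^T\de s/\delta(s)\le k+1$. Inserting \eqref{eq:lag} directly into \eqref{eq:price} would lose a factor of two. We show instead that $\Delta$ is nearly constant across most grid intervals.

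Fix $\eta>0$. Since $w'<0$ almost everywhere, \eqref{eq:price} provides $\Lambda$, independent of $k$, such that $\Delta\le\Lambda/k$ outside a set of measure $\eta$. Choose $\gamma\in\cuB$ with $\Par(\gamma)\le\ALG+1/k$. By \eqref{eq:most}, there is $K$, independent of $k$, such that all times outside a set of measure $\eta$ are $K$-regular for $\gamma$. By \eqref{eq:weak}, $\Gamma(0)-\Gamma(T)\le C/k$. Put $h=k^{-9/10}$. Then
\[
\int_h^T\big(\Gamma(s-h)-\Gamma(s)\big)\de s\le\frac{Ch}k,
\]
so $\Gamma(s-h)-\Gamma(s)\le h^{3/2}$ outside a set of measure $o(1)$.

Let $E_k$ be the set of $s$ such that $\Delta(s)\le\Lambda/k$, the time $s+h/2$ is $K$-regular, and $\Gamma(s-h/2)-\Gamma(s+h/2)\le h^{3/2}$. For large $k$, this set lies in $[1/(2K),T-1/K]$ and has measure at least $T-3\eta$. The estimates below are uniform over $s\in E_k$.

Let $s\in E_k$ and $I=[s-h/2,s+h/2]$. By Lemma \ref{lem:reg}$(b)$ and the smoothness of $r$, the function $\Delta$ is within $O(h^{5/4})=o(1/k)$ of an affine function on $I$. It is non-negative on $I$ and at most $\Lambda/k$ at the midpoint. Hence $\Delta=O(1/k)$ on $I$, and the affine function has slope $O(1/(kh))=o(1)$.

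Say $s\in[s_{j-1},s_j)$, and put $z=\max(s_{j-1},s-h/2)$. Applying \eqref{eq:lag} at $z$ gives $s_j-z=O(1/k)$. Since $h\gg1/k$, this forces $z=s_{j-1}$ and $\delta(s)=O(1/k)$. Consequently
\[
\Delta(s)\ge\Delta(s_{j-1})-o(1/k)\ge r(s_j)-r(s_{j-1})-o(1/k)=r'(s)\delta(s)-o(1/k).
\]
Since $w'$ is locally integrable, \eqref{eq:price} yields $\int_{E_k}(-w')\delta\le2\ell+o(1/k)$. By Cauchy--Schwarz,
\[
\Big(\int_{E_k}\sqrt{-w'}\Big)^2\le\int_{E_k}(-w')\delta\ \int_0^T\frac1\delta\le2(k+1)\ell+o(1).
\]
Let $k\to\infty$ and then $\eta\to0$. As $\sqrt{-w'}$ is integrable, we obtain $\liminf_kk(\ALG-\ALG_k)\ge\kappa$. This completes the proof of Theorem \ref{thm:rate}.\qed

\subsection{Proof of Corollary \ref{cor}}

For $k=O(1/\eps)$, both error terms in Theorem \ref{thm:exact} are $o(\eps)$. If $k=\lceil(1+\eta)\kappa/\eps\rceil$, Theorem \ref{thm:rate} gives $\ALG-\ALG_k\sim\eps/(1+\eta)$. If $k=\lfloor(1-\eta)\kappa/\eps\rfloor$, it gives $\ALG-\ALG_k\sim\eps/(1-\eta)$, and an algorithm with fewer rounds is a special case. Both claims follow from Markov's inequality.\qed

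\section{Proof of Theorem \ref{thm:eff}}

Let $n=k+1$, $t_j=j/n$, $\zeta=n^{-6}$ and $L=n^{12}$. Split $\R$ into $L$ intervals of equal Gaussian measure. Let $\bar g$ be the conditional mean of $g\sim\normal(0,1)$ given its interval, so that $\E|g-\bar g|\le CL^{-1/2}=C\zeta$. Let $\mathcal Z=L^{-1}\mathbb Z\cap[-1,1]$.

Consider the following linear program. Its variables are the laws $\pi_j$, $1\le j\le k$, of triples $(M'_j,\bar g_j,M'_{j+1})$ with $M'_j,M'_{j+1}\in\mathcal Z$. Its constraints are:
\begin{enumerate}
\item the marginal of $M'_{j+1}$ is the same under $\pi_j$ and $\pi_{j+1}$;
\item $\bar g_j$ is uniform on its $L$ values and independent of $M'_j$;
\item $\E[M'_{j+1}|M'_j]=M'_j$ and $|\E(M'_j)^2-t_j|\le4\zeta$.
\end{enumerate}
The objective is to maximize $\sum_jb_j(t)\E[M'_{j+1}\bar g_j]$. The constraints are linear with rational coefficients, and the program has size $k^{O(1)}$. After rounding the coefficients of the objective, we can find a feasible point within $1/k$ of the optimum in time $k^{O(1)}$.

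The optimum is at least $\ALG-C/k$. Indeed, the construction leading to \eqref{eq:unif} gives a scheme with $q=t$ and value at least $\ALG-C/k$. Put $M_0=0$. Round each $(1-\zeta)(M_j-M_{j-1})$ to a neighboring point of $L^{-1}\mathbb Z$, independently and without bias, and let $M'_j$ be the partial sums. They form a martingale with $|M'_j-(1-\zeta)M_j|\le n/L\le\zeta$. So $M'_j\in\mathcal Z$ and $|M'_j-M_j|\le2\zeta$. This gives a feasible point whose objective is within $Ck\zeta$ of the value of the scheme.

Conversely, each feasible point defines a scheme. Draw $M'_1$ from its marginal. Given a fresh standard normal $g_j$, draw $M'_{j+1}$ from $\pi_j(\,\cdot\,|M'_j,\bar g_j)$. Finally, let $\sigma$ be a random sign with conditional mean $M'_{k+1}$. This scheme has $|q_j-t_j|\le4\zeta$. It follows that $\alpha_{j+1}\le2\alpha_j$ for all $j$, and that its value differs from the objective by at most $Ck\sqrt\zeta\le C/k$.

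Run the iteration of Section 3.2 with the scheme obtained from the computed point. Its value is at least $\ALG-C/k$, so Proposition \ref{prop:value} gives both bounds of the theorem. Each coordinate is sampled by binary search in $O(\log n)$ operations, and the projections cost $O(kN)$ per step. The total is $O(k^2N)$, in addition to the linear program and the $k$ gradient evaluations.\qed

\end{document}
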